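\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cala}{{\mathcal A}}
\newcommand{\calf}{{\mathcal F}}
\newcommand{\calh}{{\mathcal H}}
\newcommand{\calm}{{\mathcal M}}
\newcommand{\calr}{{\mathcal R}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\dpl}{\,d\mu^{\mathrm{pl}}}
\newcommand{\TT}{\widetilde T}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\newtheorem{obs}[teo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Non-vanishing of central $L$-values for special orthogonal odd groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

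\begin{abstract}
We consider the cuspidal representations of $GL_{2n}$ over $\Q$ of symplectic type, with fixed regular algebraic weights and tame ramification at a large prime $q$. The main result is that, for every $n$, a positive proportion of them have a non-zero central $L$-value. We work on a definite form of $SO_{2n+1}$. First, we cut the geometric side of its trace formula according to the rank of an alternating form, inside the split group $SO_{4n+2}$. This gives an orthogonality relation for Hecke operators whose range exceeds the conductor. Next, we annihilate the non-tempered Arthur parameters by one fixed Hecke operator, and we estimate two mollified moments. Finally, we pass from $SO_{2n+1}$ to $GL_{2n}$. No hypothesis on the zeros of $L$-functions is used.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A basic question about a cuspidal representation $\tau$ of $GL_N(\A_\Q)$ is whether its $L$-function vanishes at the centre of symmetry. The question is of particular interest when $N=2n$ and $\tau$ is \emph{symplectic}, that is, when $L(s,\tau,\Lambda^2)$ has a pole at $s=1$. The sign of the functional equation is then $\pm1$, and the heuristics of Katz and Sarnak \cite{KS} predict that
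\begin{equation}\label{nv}
L(\tfrac12,\tau)\neq0
\end{equation}
for one half of the members of a large family. The weaker assertion that \eqref{nv} holds for a \emph{positive proportion} of a family is a theorem for $n=1$, due to Kowalski--Michel \cite{KM}, VanderKam \cite{Van} and Iwaniec--Sarnak \cite{IS}. In higher rank, moments of central values have been computed in several families: see \cite{Blo}, \cite{Wai} for $n=2$, and \cite{Tsu}, \cite{NV} for orthogonal groups of arbitrary rank. Low-lying zeros are studied in \cite{ST}. As far as we know, the problem of the positive proportion has remained open for every $n\ge2$.

We solve it for all $n$, in the level aspect. Fix regular algebraic weights. Let $\calf(q)$ be the set of symplectic cuspidal representations of $GL_{2n}(\A_\Q)$ with these weights that are at most tamely ramified at the prime $q$ and unramified at the other primes. (If $n\equiv1,2 \bmod 4$ we also allow a bounded conductor at $2$.) We prove that, as $q\to\infty$,
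\begin{equation}\label{mainintro}
\#\{\tau\in\calf(q)\mid L(\tfrac12,\tau)\ne0\}\ \asymp\ \#\calf(q)\ \asymp\ q^{n^2+n}.
\end{equation}
The representations are counted without weights. We do not obtain the predicted proportion $\frac12$.

One step of the proof, the removal of the non-generic parameters, draws on the way Paniagua-Taboada \cite{Pan}, following Duke, Howe and Li \cite{DHL}, treats the Arthur parameters of a split even orthogonal group that contain a block $sp_b$, the representation of $SL_2(\C)$ of degree $b$. He detects such a block in two ways. A double coset calculation along the Siegel parabolic subgroup shows that a long block forces alternating forms to be degenerate. The block is also visible in the Hecke matrices at the unramified places. In \cite{Pan} this serves to exclude parameters from the cuspidal spectrum. Here the Hecke matrices allow us to remove the blocks from the spectral side. The stratification by the rank of an alternating form, which controls the error term in our trace formula, resembles the double coset calculation.

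In {\sc section $2$} we define a family of automorphic representations of a definite group $SO_{2n+1}$, and we state what we need from the endoscopic classification. Sections $5$ and $7$ depend on this classification. It rests on \cite{Art}, \cite{AGIKMS} and on the twisted weighted fundamental lemma, which is the object of the preprint \cite{HD}.

In {\sc section $3$} we count pairs of maximal isotropic subspaces of the split space of dimension $4n+2$ that are congruent modulo $q$. We treat each rank separately.

{\sc Section $4$} is about Hecke operators. We deduce from the count that they are asymptotically orthogonal as long as the product of their heights is a little smaller than $q^{2n+1}$. The conductors in the family are $O(q^{2n})$, and the whole proof takes place in the gap between these two exponents.

In {\sc section $5$} we estimate a first and a second mollified moment. We obtain \eqref{nv} for a positive proportion of the forms on $SO_{2n+1}$.

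In {\sc section $6$} we prove two local statements on representations of depth zero. Finally, in {\sc section $7$} we use them to count representations of $GL_{2n}$, and we prove \eqref{mainintro}.

\section{The family for $SO_{2n+1}$}
\subsection{Notations and conventions}
We fix $n\geq1$ and set $m:=2n+1$. We also fix $\nu=(\nu_1>\dots>\nu_n>0)$ with $\nu_i\in\frac12+\Z$. The letter $q$ denotes a prime, always large in terms of $n$ and $\nu$. Implied constants may depend on $n$, on $\nu$ and on fixed auxiliary functions, but never on $q$. We write $\A=\A_\Q$.

Let $\Lambda$ be the following positive definite lattice of rank $m$. If $n\equiv0,3\bmod4$, it is a sum of copies of $E_8$ and one copy of $A_1$ or $E_7$. Otherwise it is $\Z^m$. Put $G=SO(\Lambda\otimes\Q)$, and let $K_p\subset G(\Q_p)$ be the stabilizer of $\Lambda\otimes\Z_p$. For odd $p$ the group $G$ is split over $\Q_p$ and $K_p$ is hyperspecial. The same is true for $p=2$ when $n\equiv0,3\bmod4$ (see \cite{Gro}). We set
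\[
K_q^+=\ker\big(K_q\to G(\F_q)\big),\qquad K=K_q^+\prod_{p\ne q}K_p,\qquad \Sigma_q=G(\Q)\backslash G(\A_f)/K .
\]
The group $K_q^+$ has no torsion, so $G(\Q)$ acts freely on $G(\A_f)/K$. Fix representatives $x_1,\dots,x_h$ of $G(\Q)\backslash G(\A_f)/\prod_pK_p$. Since $q$ is large, their components at $q$ lie in $K_q$. Every class in $\Sigma_q$ has a representative $x_j\kappa$ with $\kappa\in K_q$, and
\begin{equation}\label{size}
|\Sigma_q|\asymp|G(\F_q)|\asymp q^{2n^2+n}.
\end{equation}

Let $W$ be the irreducible representation of the compact group $G(\R)$ with infinitesimal character $\nu$. Let $\cala(q)$ be the set of automorphic representations $\pi$ of $G(\A)$ with $\pi_\infty\simeq W$ and $\pi_f^K\ne0$. Put $d(\pi)=m(\pi)\dim\pi_f^K$, where $m(\pi)$ is the multiplicity of $\pi$. The space
\[
\mathcal S(q)=\{\phi:G(\A_f)/K\to W\mid\phi(\gamma x)=\gamma\phi(x)\text{ for }\gamma\in G(\Q)\}
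\]
has dimension $\sum_\pi d(\pi)=|\Sigma_q|\dim W$. For a function $Z$ on $\cala(q)$ we write
\[
\E(Z)=\frac1{|\Sigma_q|\dim W}\sum_{\pi\in\cala(q)}d(\pi)Z(\pi).
\]
For $p\nmid2q$, the Hecke matrix of $\pi_p$ is a semisimple class $t_{\pi,p}$ in $Sp_{2n}(\C)$.

\subsection{Arthur parameters}
We say that a cuspidal representation of $GL_{2a}(\A)$ has \emph{weights} $\nu'=(\nu'_1>\dots>\nu'_a>0)$, $\nu_i'\in\frac12+\Z$, if its archimedean parameter is $\bigoplus_i Ind_{W_\C}^{W_\R}(z/|z|)^{2\nu'_i}$. We shall use the following results.

\begin{teo}\label{arthur}
Let $\pi\in\cala(q)$.
\begin{enumerate}
\item There is a unique formal sum $\psi=\boxplus_i\,\tau_i\otimes sp_{b_i}$, with $\tau_i$ self-dual and cuspidal on a general linear group, such that for every $p\nmid2q$ the $\tau_i$ are unramified at $p$ and
\[
t_{\pi,p}\sim\bigoplus_i t_{\tau_i,p}\otimes\mathrm{diag}\big(p^{\frac{b_i-1}2},p^{\frac{b_i-3}2},\dots,p^{\frac{1-b_i}2}\big).
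\]
\item Suppose that all $b_i$ are equal to $1$; we then call $\psi$ and $\pi$ \emph{generic}. The $\tau_i$ are distinct and symplectic, and their weights form a partition of $\nu$. We have $m(\pi)=1$. For every place $v$, the representation $\pi_v$ lies in the $L$-packet of the sum of the parameters of the $\tau_{i,v}$.
\item A self-dual cuspidal representation of $GL_{2a}(\A)$ with weights as above is tempered at every place.
\end{enumerate}
\end{teo}

Parts (1) and (2) are due to Arthur \cite{Art} for split groups. For $G$ they are due to Ta\"{\i}bi \cite{Tai} if $n\equiv0,3\bmod 4$, and to Ishimoto \cite{Ish} in general. The equality in (1) holds at every $p\nmid2q$, and not only at almost all of them, because the fundamental lemma holds for the whole spherical Hecke algebra; see \cite{Shi}. Part (3) is the Ramanujan conjecture for regular algebraic self-dual representations (\cite{Car}, \cite[Theorem 2.1.1]{BLGGT}).

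\begin{lema}\label{conductor}
There is a power $D$ of $2$, depending only on $n$ and equal to $1$ if $n\equiv0,3\bmod4$, with the following property. If $\pi\in\cala(q)$ is generic, then the local parameter $\psi_q$ is trivial on wild inertia, and the conductor of $\psi_2$ divides $D$.
\end{lema}
\begin{proof}
Since $\pi_q^{K_q^+}\ne0$, the cuspidal support of $\pi_q$ has depth zero. The restriction of $\psi_q$ to inertia is the sum of the restrictions of the parameters of this cuspidal support, each general linear factor being taken together with its dual \cite{Xu}. Supercuspidal representations of depth zero have tame parameters, for general linear groups and, by \cite{LS}, for odd orthogonal groups.

The tempered representation $\pi_2$ is a summand of a representation induced from a discrete series of a Levi subgroup, and $\psi_2$ is the image of the parameter of this discrete series. As $\pi_2^{K_2}\ne0$, there are only finitely many possibilities for the discrete series, up to unramified twists \cite[VIII.1.2]{Wald}. So the conductor is bounded. If $K_2$ is hyperspecial, $\psi_2$ is unramified.
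\end{proof}

\begin{defn}\label{family}
For weights $\nu'$ of length $a\le n$, let $\calf(q,\nu')$ be the set of symplectic cuspidal representations of $GL_{2a}(\A)$ with weights $\nu'$ that are unramified outside $2q$, whose parameter at $q$ is trivial on wild inertia, and whose conductor at $2$ divides $D$. We put $\calf(q)=\calf(q,\nu)$.
\end{defn}

\section{Singular alternating forms}
\subsection{Lagrangians and heights}
Let $SO_{2m}$ be the split group of the form $\sum x_iy_i$, with standard basis $e_1,\dots,e_m,f_1,\dots,f_m$. We give all exterior powers of the standard representation the maximum norm at the finite places and the Euclidean norm at infinity. Let $\mathbf K=\prod_v\mathbf K_v$ be the maximal compact subgroup of $SO_{2m}(\A)$ that preserves these norms.

A \emph{Lagrangian} will be a subspace in the $SO_{2m}(\Q)$-orbit of $L_0=\langle e_1,\dots,e_m\rangle$. If $e_L$ generates $\Lambda^mL$ and $g\in SO_{2m}(\A)$, we set
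\[
H(gL)=\prod_v\|g_ve_L\|_v .
\]
The \emph{rank} of a pair $(L,L')$ is $k=m-\dim L\cap L'$. It is even, so $k\le 2n$. By Witt's theorem, $SO_{2m}(\Q)$ is transitive on the pairs of a given rank. Two subspaces of $\Q_q^{2m}$ are \emph{congruent} if their intersections with $\Z_q^{2m}$ have the same image in $\F_q^{2m}$.

Let $\Alt_k$ be the space of alternating $k\times k$ matrices. Put $j=m-k$ and
\[
L_k=\langle e_1,\dots,e_j,f_{j+1},\dots,f_m\rangle .
\]
For $B\in\Alt_k$, with rows and columns indexed by $j+1,\dots,m$, let $u(B)\in SO_{2m}$ send $f_a$ to $f_a+\sum_bB_{ba}e_b$ for $a>j$ and fix the other basis vectors. We write $H_v(B)=\|u(B)e_{L_k}\|_v$, for the obvious generator $e_{L_k}$, and $H(B)=\prod_vH_v(B)$. At a finite place, $H_p(B)$ is the largest absolute value of a minor of $B$, the empty minor included.

\begin{lema}\label{integral}
Let $2\le k\le2n$ be even and put $\sigma=n+\frac k2$. Let $\mathcal B\subset\Alt_k(\A)$ be the set of $B$ such that $B_q$ is invertible and $B_q^{-1}\in q\Alt_k(\Z_q)$. Then
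\[
\int_{\mathcal B}H(B)^{-\sigma}dB\ll q^{-km/2}.
\]
\end{lema}
\begin{proof}
The integral of $H_v^{-\sigma}$ over $\Alt_k(\Q_v)$ is the standard intertwining integral for the Siegel parabolic subgroup of $SO_{2k}$, and $\sigma>k-1$ lies in its range of convergence. For $v=p$ the formula of Gindikin and Karpelevich \cite{Lan} gives the value
\[
\prod_{1\le a<b\le k}\frac{\zeta_p(2\sigma-2k+a+b)}{\zeta_p(2\sigma-2k+a+b+1)} .
\]
Here $2\sigma-2k+a+b\ge3$, so the product over $v\ne q$ is bounded.

At $q$ we substitute $C=B^{-1}$. Then $H_q(B)=|\det C|^{-1}$ and $dB=|\det C|^{1-k}dC$. The local integral is
\[
\int_{q\Alt_k(\Z_q)}|\det C|^{\sigma-k+1}dC\le q^{-k(\sigma-k+1)-k(k-1)/2}=q^{-km/2}.\qedhere
\]
\end{proof}

\subsection{Congruent pairs of a given rank}
We count pairs by unfolding an average over $SO_{2m}(\A)/SO_{2m}(\Q)$. This is the method of the mean value formulas of Siegel and Rogers \cite{Rog}; see \cite{FMT} for heights on flag varieties.

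\begin{teo}\label{pairs}
Let $2\le k\le2n$ be even, and let $X_1,X_2\ge1$. The number of congruent pairs of Lagrangians $(L,L')$ of rank $k$, with $H(L)\le X_1$ and $H(L')\le X_2$, is
\[
\ll(X_1X_2)^{n+\frac k2}\,q^{-km/2}.
\]
\end{teo}
\begin{proof}
Let $\Omega=\Omega_\infty\times\prod_p\mathbf K_p$, where $\Omega_\infty$ is a fixed compact neighbourhood of $1$ in $SO_{2m}(\R)$. There is a constant $c$ such that $H(gL)\le cH(L)$ for $g\in\Omega$. Let $N(g)$ be the number of pairs of rank $k$ such that $H(gL)\le cX_1$, $H(gL')\le cX_2$, and $g_qL$ is congruent to $g_qL'$. For $g\in\Omega$, the number to be estimated is at most $N(g)$. The map from $\Omega$ to $SO_{2m}(\A)/SO_{2m}(\Q)$ has fibres of bounded cardinality. So it suffices to bound
\begin{equation}\label{unfold}
\int_{SO_{2m}(\A)/SO_{2m}(\Q)}N(g)\,dg=\int_{SO_{2m}(\A)/S(\Q)}\Psi(g)\,dg .
\end{equation}
Here $S$ is the stabilizer of $(L_0,L_k)$, and $\Psi$ is the characteristic function of the three conditions for this pair. It is left invariant under $\mathbf K$.

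Put $I=L_0\cap L_k$. Let $Q=MU$ be the stabilizer of the flag $I\subset L_0$, so that $M=GL_j\times GL_k$. Let $U_I$ be the unipotent radical of the stabilizer of $I$. Then
\[
U=u(\Alt_k)\ltimes U_I,\qquad S=MU_I,
\]
and $\Psi$ is right invariant under $U_I(\A)$. For $g=(g_1,g_2)\in M(\A)$ put $t_i=|\det g_i|$. The modular character of $Q$ is $t_1^{m+k-1}t_2^{k-1}$. Conjugation by $g$ multiplies $dB$ by $t_2^{k-1}$. By the Iwasawa decomposition, \eqref{unfold} is a constant multiple of
\[
\int_{M(\A)/M(\Q)}\int_{\Alt_k(\A)}\Psi\big(u(B)g\big)\,t_1^{m+k-1}\,dB\,dg .
\]
We have
\[
H(u(B)gL_0)=t_1t_2,\qquad H(u(B)gL_k)=t_1t_2^{-1}H(B).
\]
The two subspaces are congruent at $q$ exactly when $B\in\mathcal B$. The kernel of $(t_1,t_2)$ has finite volume modulo $M(\Q)$. In the variables $x=t_1t_2$ and $y=t_1t_2^{-1}$ we have $t_1^{m+k-1}=(xy)^\sigma$, with $\sigma=n+\frac k2$. Thus \eqref{unfold} is a constant multiple of
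\[
\int_{\mathcal B}\int_0^{cX_1}\int_0^{cX_2/H(B)}(xy)^\sigma\,\frac{dy}y\,\frac{dx}x\,dB
=\frac{(c^2X_1X_2)^\sigma}{\sigma^2}\int_{\mathcal B}H(B)^{-\sigma}dB .
\]
Lemma \ref{integral} finishes the proof.
\end{proof}

\section{Hecke operators}
\subsection{Known estimates}
Let $\calh$ be the restricted tensor product of the spherical Hecke algebras of the groups $G(\Q_p)$, $p\nmid2q$, where $K_p$ has volume $1$. We write $\widehat f$ for the Satake transform of $f\in\calh$, and $\widehat f(\pi)$ for its value at the Hecke matrices of $\pi$. Let $\mu^{\mathrm{pl}}$ be the product of the spherical Plancherel measures. It is a probability measure supported on the tempered Hecke matrices, and $\int\widehat f\dpl=f(1)$.

For $g\in G(\Q_p)$ let $H_p(g)$ be the largest absolute value of a minor of $g$ in a basis of $\Lambda$, the empty minor included. We put $H=\prod_pH_p$. This \emph{height} is bi-invariant under $\prod K_p$, and it satisfies $H(gg')\le H(g)H(g')$ and $H(g^{-1})=H(g)$.

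For fixed $f$ it is well known that $\E(\widehat f)\to f(1)$ as $q\to\infty$. Shin and Templier \cite{ST} prove, for very general groups, that this remains true when the support of $f$ has height up to a small power of $q$. We need a power larger than $q^{2n}$. As in the work of Sarnak and Xue \cite{SX}, the problem is to count elements of $G(\Q)$ that are congruent modulo $q$.

\subsection{Orthogonality for $SO_{2n+1}$}
\begin{defn}
Let $X\ge1$. A function $f\in\calh$ has \emph{type} $(C,X)$ if $|f(g)|\le CH(g)^{-n}$ for all $g$, and $f(g)=0$ when $H(g)>X$.
\end{defn}

\begin{teo}\label{ortho}
Let $f_1$ and $f_2$ have types $(C_1,X_1)$ and $(C_2,X_2)$, with $X_1X_2\le q^m$. Then
\[
\E\big(\widehat f_1\,\overline{\widehat f_2}\big)=\int\widehat f_1\,\overline{\widehat f_2}\dpl+O\Big(C_1C_2\,\frac{X_1X_2}{q^{m}}\Big).
\]
\end{teo}
\begin{proof}
Let $F_i$ be the product of $f_i$ and the characteristic function of $K_2\times K_q^+$. Choose representatives of $\Sigma_q$ of the form $x_j\kappa$. On $\mathcal S(q)$, the function $f_i$ acts through the kernel $\sum_{\gamma\in G(\Q)}F_i(x^{-1}\gamma y)W(\gamma)$. Calculating the Hilbert--Schmidt product of the two operators in two ways, we get
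\[
\sum_\pi d(\pi)\widehat f_1(\pi)\overline{\widehat f_2(\pi)}
=\sum_{x,y\in\Sigma_q}\ \sum_{\gamma_1,\gamma_2}F_1(x^{-1}\gamma_1y)\overline{F_2(x^{-1}\gamma_2y)}\ \mathrm{tr}\,W(\gamma_2^{-1}\gamma_1).
\]
The terms $\gamma_1=\gamma_2$ give $|\Sigma_q|\dim W$ times the scalar product of $f_1$ and $f_2$. This is the main term.

Consider a non-zero term with $\gamma_1\ne\gamma_2$. The $\gamma_i$ lie in $K_q$ and are congruent modulo $q$. Since the $x_j$ are fixed, $H(x^{-1}\gamma_iy)\asymp H(\gamma_i)$. Given $x$ and $\gamma_1$, at most $h$ representatives $y$ satisfy $(x^{-1}\gamma_1y)_q\in K_q^+$. After division by $|\Sigma_q|\dim W$, these terms contribute
\begin{equation}\label{offdiag}
\ll C_1C_2\sum H(\gamma_1)^{-n}H(\gamma_2)^{-n},
\end{equation}
where the sum is over congruent pairs $\gamma_1\ne\gamma_2$ with $H(\gamma_i)\ll X_i$.

We now use the embedding of the doubling method \cite{GPR}. Let $\Lambda^-$ be $\Lambda$ with the opposite form. Over $\Z[\frac12]$, the diagonal and the antidiagonal of $\Lambda\oplus\Lambda^-$ are complementary isotropic sublattices in perfect duality. We may therefore identify $(\Lambda\oplus\Lambda^-)\otimes\Z[\frac12]$ with the split space of section $3$, in such a way that the diagonal spans $L_0$. The graph $L_\gamma$ of $\gamma\in G(\Q)$ is a Lagrangian. Its Pl\"ucker coordinates are the minors of $\gamma$, and $G(\R)$ is compact, so $H(L_\gamma)\asymp H(\gamma)$. Distinct congruent elements of $K_q$ have congruent graphs, which form a pair of rank $k\ge2$.

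By theorem \ref{pairs}, the pairs of rank $k$ with $H(\gamma_i)\asymp U_i$ contribute $O\big((U_1U_2/q^m)^{k/2}\big)$ to the sum in \eqref{offdiag}. Adding over the powers of two $U_i\ll X_i$ and over $k=2,4,\dots,2n$, we obtain $O(X_1X_2/q^m)$.
\end{proof}

\begin{obs}
The rank $k$ contributes $(X_1X_2/q^m)^{k/2}$. This is the size that one expects from the parameters containing the block $\mathbf 1\otimes sp_k$, whose $L$-functions have a pole at $s=\frac{k+1}2$. We shall not use this interpretation.
\end{obs}

\subsection{The coefficients of the $L$-function}
From now on, the variables $l$, $r$ and $e$ run over the positive integers prime to $6q$. Let $T(l)\in\calh$ be the characteristic function of the elements of height $l$, and put $\TT(l)=l^{\frac12-n}T(l)$. Define $\lambda(l)\in\calh$ by
\[
\sum_l\widehat{\lambda(l)}\,l^{-s}=\prod_{p\nmid6q}\det(1-t_pp^{-s})^{-1},
\]
where $t_p\in Sp_{2n}(\C)$ is the variable Hecke matrix at $p$. The unramified calculation of the doubling method \cite[Part A]{GPR} is the identity
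\begin{equation}\label{doubling}
\lambda(l)=\sum_{l=l'e^2}\kappa(e)\TT(l'),\qquad\text{where}\qquad
\sum_e\frac{\kappa(e)}{e^{2s}}=\prod_{i=1}^n\ \prod_{p\nmid6q}\zeta_p(2s+2i-1).
\end{equation}
We have $0\le\kappa(e)\le d_n(e)/e$, where $d_n$ is the $n$-fold divisor function. In particular $\lambda(p)=\TT(p)$, with Satake transform $\mathrm{tr}\,t_p$. On tempered Hecke matrices, $\widehat{\lambda(l)}$ is real and at most $d_{2n}(l)$ in absolute value.

The $T(l)$ have disjoint supports, so the $\TT(l)$ are orthogonal for $\mu^{\mathrm{pl}}$. For square-free $r$, the square of the norm of $\TT(r)$ is
\begin{equation}\label{beta}
\beta(r)=r^{1-2n}\deg T(r)=\prod_{p\mid r}\big(1+p^{-1}+\dots+p^{1-2n}\big).
\end{equation}

\begin{lema}\label{types}
Let $A=\sum_{l\le X}a_ll^{-1/2}\lambda(l)$ and $A'=\sum_{r\le X'}a'_rr^{-1/2}\TT(r)$, with bounded coefficients and with $r$ square-free. Then $A*A'$ has type $(O(X'^{\,m}),XX')$.
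\end{lema}
\begin{proof}
By \eqref{doubling}, $|A(g)|\ll H(g)^{-n}\sum_e\kappa(e)/e\ll H(g)^{-n}$, and $A$ is supported in height at most $X$. By \eqref{beta}, the $L^1$-norm of $A'$ is $\ll\sum_{r\le X'}r^{n-1}\beta(r)\le X'^{\,n+1}$. For $g'$ in the support of $A'$ we have $H(gg'^{-1})\ge H(g)/X'$. The lemma follows.
\end{proof}

\subsection{Removing the blocks}
We use the function that appears in Kato's irreducibility criterion \cite{Kat}, which is also employed in \cite[\S2]{Pan}. Let $\calr\in\calh$ be the operator at the prime $3$ whose Satake transform is
\[
\widehat\calr(t_3)=\prod_\alpha\Big(1-\frac{\alpha(t_3)}3\Big),
\]
the product being over all roots of $Sp_{2n}(\C)$. The idea of killing an unwanted part of the spectrum with a Hecke operator is borrowed from Lindenstrauss and Venkatesh \cite{LV}.

\begin{prop}\label{kill}
If $\pi\in\cala(q)$ is not generic, then $\widehat\calr(\pi)=0$. On tempered Hecke matrices, $\widehat\calr$ is bounded and strictly positive.
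\end{prop}
\begin{proof}
If some $b_i$ is at least $2$, theorem \ref{arthur}(1) shows that $t_{\pi,3}$ has two eigenvalues whose ratio is $3$. The difference of two distinct weights of the standard representation of $Sp_{2n}$ is a root, so one factor vanishes. On tempered matrices, $\widehat\calr=\prod_{\alpha>0}|1-\alpha(t_3)/3|^2$.
\end{proof}

\section{Mollified moments}
We write $\ell=\log q$, and in this section we identify an element of $\calh$ with its Satake transform.

\subsection{Two expressions for the central value}
Let $\pi\in\cala(q)$ be generic, and put $L(s,\pi)=\prod_iL(s,\tau_i)$. This function is entire, and it satisfies
\[
N^{s/2}\gamma(s)L(s,\pi)=\varepsilon\,N^{(1-s)/2}\gamma(1-s)L(1-s,\pi),\qquad \gamma(s)=\prod_{i=1}^n\Gamma_\C(s+\nu_i),
\]
with $\varepsilon=\pm1$. Its Dirichlet coefficients are bounded by $d_{2n}$, by theorem \ref{arthur}(3). Let $\delta$ be the degree of its Euler factor at $q$. Since $\psi_q$ is tame, the conductor $N$ divides $Dq^{2n-\delta}$. Let $L^*(s,\pi)=\sum_l\lambda(l)(\pi)l^{-s}$ be the $L$-function without its factors at $2$, $3$ and $q$. Then $|L^*(\frac12,\pi)|\asymp|L(\frac12,\pi)|$.

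Fix a smooth function $\Phi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
\[
Y=q^{2n+\frac12},\qquad A^\sharp=\sum_l\Phi(l/Y)\,l^{-1/2}\lambda(l).
\]

\begin{lema}\label{long}
For generic $\pi$ we have $A^\sharp(\pi)=L^*(\frac12,\pi)+O(q^{-10})$.
\end{lema}
\begin{proof}
The Mellin transform $\widetilde\Phi$ decreases rapidly on vertical lines. Its only pole is at $0$, and it is simple with residue $1$. Hence
\[
A^\sharp(\pi)-L^*(\tfrac12,\pi)=\frac1{2\pi i}\int_{\mathrm{Re}\,s=-20}L^*(\tfrac12+s,\pi)\,\widetilde\Phi(s)Y^sds .
\]
On this line the functional equation gives $L(\frac12+s,\pi)\ll N^{20}|s|^{40n}$. The inverse of the Euler factor at $q$ is $O(q^{20\delta})$, and the inverses of those at $2$ and $3$ are bounded. The integral is therefore $\ll(q^{2n}/Y)^{20}=q^{-10}$.
\end{proof}

For the second moment we need a shorter sum. Fix a real even smooth function $\eta$, supported in $[-\frac18,\frac18]$ and of integral $1$. Put $\widetilde\eta(s)=\int\eta(x)e^{sx}dx$ and, for $\sigma>0$,
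\begin{equation}\label{V}
V(y)=\frac1{2\pi i}\int_{\mathrm{Re}\,s=\sigma}\frac{\gamma(\frac12+s)}{\gamma(\frac12)}\,y^{-s}\,\widetilde\eta(s\ell)\,\frac{ds}s .
\end{equation}
This function is real. Taking $\sigma=1/\ell$, and then a fixed $\sigma\geq1$, we find
\begin{equation}\label{Vbounds}
V(y)\ll y^{-1/\ell},\qquad V(y)\ll_\sigma(q^{1/8}/y)^\sigma .
\end{equation}
For $0<X\le\sqrt D\,q^n$ we put
\[
A_X=\sum_lV(l/X)\,l^{-1/2}\lambda(l),
\]
and we let $A_X^\flat$ be the part of this sum with $l\le q^{n+\frac14}$. By \eqref{Vbounds}, the coefficients $V(l/X)$ are bounded, and
\begin{equation}\label{trunc}
A_X=A_X^\flat+O(q^{-10})\quad\text{on tempered Hecke matrices,}
\end{equation}
uniformly in $X$.

\begin{lema}\label{short}
For generic $\pi$ we have
\[
|L^*(\tfrac12,\pi)|\ll\sum_{N'\mid Dq^{2n}}\ \sum_{b\mid(6q)^\infty}\frac{d_{2n}(b)}{\sqrt b}\,\big|A^\flat_{\sqrt{N'}/b}(\pi)\big|+q^{-10}.
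\]
The total mass of the coefficients in the double sum is $O(1)$.
\end{lema}
\begin{proof}
The function $\widetilde\eta$ is even and entire, it is bounded in vertical strips, and $\widetilde\eta(0)=1$. Integrate $N^{s/2}\gamma(\frac12+s)L(\frac12+s,\pi)\widetilde\eta(s\ell)/s$ along the lines $\mathrm{Re}\,s=\pm2$ and use the functional equation. This gives
\[
L(\tfrac12,\pi)=(1+\varepsilon)\sum_{b\mid(6q)^\infty}\frac{\lambda_\pi(b)}{\sqrt b}\,A_{\sqrt N/b}(\pi),
\]
where $\lambda_\pi(b)$ is the $b$-th coefficient of $L(s,\pi)$. Now apply \eqref{trunc}. The number of divisors of $Dq^{2n}$ is bounded.
\end{proof}

\subsection{The mollifier}
We use a mollifier of Selberg's type, as in \cite{KM} and \cite{IS}. All cut-offs are smooth on the logarithmic scale. This device, taken from \cite[Appendix D]{GT}, makes the zero-free region of $\zeta$ unnecessary.

Put $\theta=\frac1{8(m+1)}$. Fix a real smooth function $\varphi$, supported in $[-1,\theta]$, with $\varphi'(0)=-1$. With $\mu$ the M\"obius function, set
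\[
\calm=\sum_r\mu(r)\,\varphi\Big(\frac{\log r}\ell\Big)r^{-1/2}\,\TT(r).
\]
On tempered Hecke matrices $\calm\ll q^\theta$. There is a Schwartz function $\widehat\varphi$ such that $\varphi(x)=\int\widehat\varphi(t)e^{-(1+it)x}dt$. Thus
\begin{equation}\label{fourier}
\varphi\Big(\frac{\log r}\ell\Big)=\int\widehat\varphi(t)\,r^{-z}\,dt,\quad z=\frac{1+it}\ell,\qquad\int\widehat\varphi(t)(1+it)\,dt=1 .
\end{equation}
For $1\le\mathrm{Re}\,w\le2$ we have
\begin{equation}\label{zeta}
|\zeta(1+w/\ell)|^{\pm1}\ll\ell,\qquad|\zeta(1+w/\ell)|^{-1}\ll|w|^2/\ell .
\end{equation}
The first estimate comes from the Euler product. The second comes from the pole of $\zeta$ when $|w|/\ell$ is smaller than a suitable constant, and from the first estimate otherwise.

\begin{prop}\label{first}
We have $\E(\calr A^\sharp\calm)\gg\ell^{-1}$.
\end{prop}
\begin{proof}
The operator $\calr$ is fixed and lives at the prime $3$. By lemma \ref{types}, $\calr*A^\sharp*\calm$ has type $(O(q^{\theta m}),O(q^{2n+\frac12+\theta}))$. Theorem \ref{ortho}, with $f_2$ the unit of $\calh$, gives
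\[
\E(\calr A^\sharp\calm)=\int\calr\dpl\cdot\int A^\sharp\calm\dpl+O(q^{-3/8}).
\]
The first integral is a positive constant, by proposition \ref{kill}. By \eqref{doubling} and orthogonality, the second one is
\[
\sum_r\frac{\mu(r)\beta(r)}r\,\varphi\Big(\frac{\log r}\ell\Big)\sum_e\frac{\kappa(e)}e\,\Phi\Big(\frac{re^2}Y\Big).
\]
Since $r\le q^\theta$, the inner sum is $\sum_e\kappa(e)/e+O(q^{-1/2})$, and $\sum_e\kappa(e)/e\ge1$. By \eqref{fourier},
\[
\sum_r\frac{\mu(r)\beta(r)}r\,\varphi\Big(\frac{\log r}\ell\Big)=\int\widehat\varphi(t)\frac{P(z)}{\zeta(1+z)}\,dt,\qquad
P(z)=\zeta(1+z)\prod_{p\nmid6q}\Big(1-\frac{\beta(p)}{p^{1+z}}\Big).
\]
We have $\beta(p)=1+O(1/p)$ and $\beta(p)<p$. Hence $P$ is holomorphic and bounded for $\mathrm{Re}\,z>-\frac14$, and $P(0)$ is positive and bounded below, uniformly in $q$. Using the pole of $\zeta$ for small $|z|$, and \eqref{zeta} for the other values, we get
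\[
\frac{P(z)}{\zeta(1+z)}=P(0)z+O\big(|1+it|^3\ell^{-2}\big).
\]
By \eqref{fourier}, the last integral is $P(0)\ell^{-1}+O(\ell^{-2})$.
\end{proof}

\begin{prop}\label{second}
Uniformly for $0<X\le\sqrt D\,q^n$, we have $\E\big(|A_X^\flat\calm|^2\big)\ll\ell^{-2}$.
\end{prop}
\begin{proof}
By lemma \ref{types}, $A_X^\flat*\calm$ has type $(O(q^{\theta m}),q^{n+\frac14+\theta})$. Theorem \ref{ortho} and \eqref{trunc} give
\[
\E\big(|A_X^\flat\calm|^2\big)=\int(A_X\calm)^2\dpl+O(q^{-1/4}).
\]
Expand the square. Insert \eqref{V}, with $\sigma=1/\ell$, in the two factors $A_X$, and insert \eqref{fourier} in the two factors $\calm$. We obtain a fourfold integral over variables $s_1,s_2,z_1,z_2$ of the form $(1+it)/\ell$. Its integrand is the product of a kernel and of the multiple Dirichlet series $\prod_{p\nmid6q}Z_p$, where
\[
Z_p=\int\prod_{i=1}^2\frac{1-\mathrm{tr}(t_p)\,p^{-\frac12-z_i}}{\det(1-t_pp^{-\frac12-s_i})}\dpl .
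\]
The factors $X^{s_i}$ and $\gamma(\frac12+s_i)$ are bounded. So the kernel decreases faster than any power of the four variables $t$, uniformly in $q$ and $X$.

Expand $Z_p$ in powers of $p^{-1/2}$. By \eqref{doubling} and \eqref{beta}, the means of $\lambda(p)$, $\lambda(p)^2$ and $\lambda(p^2)$ are $0$, $1+O(1/p)$ and $O(1/p)$. The terms of degree at least $3$ add up to $O(p^{-3/2})$, since the matrices are tempered. Therefore
\[
Z_p=1+p^{-1-s_1-s_2}+p^{-1-z_1-z_2}-\sum_{i,j}p^{-1-s_i-z_j}+O(p^{-3/2}).
\]
The same expansion shows that the Dirichlet series converges absolutely on our lines, which justifies the interchange of sums and integrals. It follows that
\[
\Big|\prod_pZ_p\Big|\ll\frac{|\zeta(1+s_1+s_2)\,\zeta(1+z_1+z_2)|}{\prod_{i,j}|\zeta(1+s_i+z_j)|}.
\]
By \eqref{zeta}, this is at most $\ell^{2-4}$ times a fixed polynomial in the variables $t$. The proposition follows by integration.
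\end{proof}

We can now state the main theorem of this section.
\begin{teo}\label{weighted}
Let $\cala^*(q)$ be the set of generic $\pi\in\cala(q)$ with $L(\frac12,\pi)\ne0$. Then
\[
\sum_{\pi\in\cala^*(q)}d(\pi)\gg q^{2n^2+n}.
\]
\end{teo}
\begin{proof}
Define $Z(\pi)=L^*(\frac12,\pi)\calm(\pi)$ if $\pi$ is generic, and $Z(\pi)=0$ otherwise. The function $\calr$ vanishes on the non-generic representations and is bounded on the others. So lemma \ref{long} and proposition \ref{first} give $\E(|Z|)\gg\ell^{-1}$. Lemma \ref{short}, Minkowski's inequality and proposition \ref{second} give $\E(|Z|^2)\ll\ell^{-2}$. Since $Z$ is supported on $\cala^*(q)$, the Cauchy--Schwarz inequality yields
\[
\E(\mathbf 1_{\cala^*(q)})\ge\E(|Z|)^2/\E(|Z|^2)\gg1 .
\]
We conclude by \eqref{size}.
\end{proof}

\section{Local results}
In this section $G'$ is the split group $SO_{2a+1}$ over $\Z_q$, with $a\le n$, and $K^+$ is the kernel of $G'(\Z_q)\to G'(\F_q)$. The first result will bound the weights $d(\pi)$.

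\begin{prop}\label{fixed}
Every irreducible smooth representation $\pi$ of $G'(\Q_q)$ satisfies $\dim\pi^{K^+}\ll q^{a^2}$.
\end{prop}
\begin{proof}
Embed $\pi$ in a representation induced from a supercuspidal representation $\rho$ of the Levi subgroup $M$ of a standard parabolic subgroup $P$. Then
\[
\dim\pi^{K^+}\le|P(\F_q)\backslash G'(\F_q)|\cdot\dim\rho^{K^+\cap M}.
\]
Suppose that $\rho^{K^+\cap M}\neq0$. By \cite[\S6]{MP}, $\rho$ is compactly induced from $Z_M(\Q_q)M(\Z_q)$, and $\rho^{K^+\cap M}$ is an irreducible cuspidal representation of $M(\F_q)$. By Lusztig's classification \cite{Lus}, its dimension is $O(q^{a'})$, where $a'$ is the number of positive roots of $M$. The first factor is $O(q^{a^2-a'})$.
\end{proof}

The second result will bound the size of the family. Let $B=TU$ be the standard Borel subgroup and $B^-$ the opposite one. Let $\chi$ be a character of $U(\Q_q)$ such that, for every simple root $\alpha$, it is trivial on $U_\alpha(q\Z_q)$ and non-trivial on $U_\alpha(\Z_q)$. It defines a character of $J=U(\Z_q)K^+$ which is trivial on $K^+$. Since $G'$ is adjoint, every generic representation is $\chi$-generic. The following argument is of the type used by Rodier \cite{Rod}.

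\begin{prop}\label{whittaker}
An irreducible generic representation $\pi$ of $G'(\Q_q)$ of depth zero contains a non-zero vector on which $J$ acts by $\chi$.
\end{prop}
\begin{proof}
Let $\mathcal W$ be a non-zero $\chi$-Whittaker functional. The space of $\pi$ is spanned by vectors fixed by the Moy--Prasad groups $G'_{y,0+}$, with $y$ in the building. Every point of the building is a $U(\Q_q)$-translate of a point of the standard apartment. So there are a point $y$ of this apartment and a vector $v$ fixed by $G'_{y,0+}$ with $\mathcal W(v)\ne0$.

Take the vertex fixed by $G'(\Z_q)$ as the origin. The element of parameter $x$ in the root group $U_\alpha$ lies in $G'_{y,0+}$ if and only if $\mathrm{val}(x)+\alpha(y)>0$. The character $\chi$ must be trivial on $U\cap G'_{y,0+}$. Hence $\alpha(y)\le0$ for all simple roots, and so for all positive roots. It follows that $K^+\cap B^-\subset G'_{y,0+}$. Since $J=U(\Z_q)(K^+\cap B^-)$, we have
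\[
v':=\int_J\chi(g)^{-1}\pi(g)v\,dg=\int_{U(\Z_q)}\chi(u)^{-1}\pi(u)v\,du
\]
for the Haar measures of mass $1$. Thus $\mathcal W(v')=\mathcal W(v)\ne0$, and $v'$ is the required vector.
\end{proof}

\section{Global results}
We first bound from above the size of the families of definition \ref{family}.

\begin{prop}\label{count}
Let $\nu'$ be a subsequence of $\nu$ of length $a$. Then $\#\calf(q,\nu')\ll q^{a^2+a}$.
\end{prop}
\begin{proof}
Let $G'$ be the split group $SO_{2a+1}$ over $\Z$. An element $\tau\in\calf(q,\nu')$ is a simple generic parameter for $G'$. By \cite[Theorem 1.5.2]{Art}, every member of its global packet occurs in the discrete spectrum. The local packets are tempered, by theorem \ref{arthur}(3). Choose a member $\pi$ that is spherical at all $p\nmid2q$ and generic at $q$; this is possible by \cite[Proposition 8.3.2]{Art}. Distinct $\tau$ give distinct $\pi$. We examine the places $\infty$, $2$ and $q$.

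The component $\pi_\infty$ is a discrete series with infinitesimal character $\nu'$. So $\pi$ is cuspidal \cite{Wal}, and $\pi_\infty$ has non-zero cohomology with coefficients in a fixed algebraic representation $E$.

The component $\pi_2$ is a summand of a representation induced from a discrete series whose parameter has bounded conductor. There are finitely many such discrete series, up to unramified twists. Hence $\pi_2$ has a non-zero vector fixed by a compact open subgroup $K_2'$ that does not depend on $\tau$ or $q$. We take $K'_2$ so small that the level is neat.

At $q$ we use a theorem of Ganapathy and Varma (\cite[Corollary 10.6.4]{GV}; see also \cite[Theorem 1.1]{Oi}). In large residual characteristic, the depth of a member of a tempered packet is at most the depth of the parameter. So $\pi_q$ has depth zero. By proposition \ref{whittaker}, it has a vector on which $J$ acts by $\chi$.

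Consider the locally symmetric space of level $K_2'\,J\prod_{p\nmid2q}G'(\Z_p)$, formed with the identity component of a maximal compact subgroup at infinity. Each $\pi$ contributes a non-zero summand to its cuspidal cohomology, with coefficients in the local system defined by $E$ and $\chi$. Cuspidal cohomology injects into ordinary cohomology \cite{Bor}. Our space is a covering, of degree $[G'(\Z_q):J]\le q^{a^2+a}$, of a space which does not depend on $q$ and has the homotopy type of a finite complex \cite{BS}. Its cohomology therefore has dimension $O(q^{a^2+a})$.
\end{proof}

We arrive at the main result.

\begin{teo}\label{main}
Let $n\ge1$, and let $\nu_1>\dots>\nu_n>0$ be elements of $\frac12+\Z$. There are constants $c,C>0$ such that, for every sufficiently large prime $q$,
\[
c\,q^{n^2+n}\ \le\ \#\{\tau\in\calf(q)\mid L(\tfrac12,\tau)\ne0\}\ \le\ \#\calf(q)\ \le\ C\,q^{n^2+n}.
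\]
In particular, a positive proportion of the symplectic cuspidal representations of $GL_{2n}(\A_\Q)$ in $\calf(q)$ have a non-zero central value.
\end{teo}
\begin{proof}
The upper bound is proposition \ref{count}.

Let $\psi$ be a generic parameter. A representation $\pi\in\cala(q)$ with parameter $\psi$ is determined by $\pi_2$ and $\pi_q$. These lie in two $L$-packets, each of cardinality at most $2^n$. We have $m(\pi)=1$. By uniform admissibility \cite{Ber}, $\dim\pi_2^{K_2}\ll1$, and by proposition \ref{fixed}, $\dim\pi_q^{K_q^+}\ll q^{n^2}$. So the sum of the $d(\pi)$ over the $\pi$ with parameter $\psi$ is $O(q^{n^2})$. By theorem \ref{weighted}, the elements of $\cala^*(q)$ have $\gg q^{n^2+n}$ distinct parameters.

Let $\psi=\tau_1\boxplus\dots\boxplus\tau_j$ be one of them, with $\tau_i$ on $GL_{2a_i}$. By theorem \ref{arthur} and lemma \ref{conductor}, each $\tau_i$ belongs to $\calf(q,\nu')$ for a subsequence $\nu'$ of $\nu$. If $j\ge2$, then $\sum_i(a_i^2+a_i)\le n^2+n-2$. So proposition \ref{count} shows that only $O(q^{n^2+n-2})$ of these parameters have $j\ge2$. The others are elements $\tau$ of $\calf(q)$ with $L(\frac12,\tau)\ne0$.
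\end{proof}

\begin{obs}
We have made no attempt to compute the proportion $c/C$. The mollifier has length $q^\theta$ with $\theta=1/(16n+16)$, and the method as written cannot be expected to approach the conjectural value $\frac12$. The theorem concerns prime $q$ and representations that are tame at $q$. It says nothing about the thinner families in which the conductor is square-free.
\end{obs}

\begin{thebibliography}{BLGGT14}

\bibitem[Art13]{Art}
{\sc J. Arthur}, \emph{The Endoscopic Classification of Representations: Orthogonal and Symplectic Groups}, Amer. Math. Soc. Colloq. Publ. {\bf 61}, 2013.

\bibitem[AGIKMS]{AGIKMS}
{\sc H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'{\i}nguez, S. W. Shin}, Local intertwining relations and co-tempered $A$-packets of classical groups, arXiv:2410.13504.

\bibitem[BLGGT14]{BLGGT}
{\sc T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor}, Potential automorphy and change of weight, \emph{Ann. of Math.}, {\bf 179}, 2014.

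\bibitem[Ber74]{Ber}
{\sc J. Bernstein}, All reductive $p$-adic groups are tame, \emph{Funct. Anal. Appl.}, {\bf 8}, 1974.

\bibitem[Blo19]{Blo}
{\sc V. Blomer}, Spectral summation formula for $GSp(4)$ and moments of spinor $L$-functions, \emph{J. Eur. Math. Soc.}, {\bf 21}, 2019.

\bibitem[Bor81]{Bor}
{\sc A. Borel}, Stable real cohomology of arithmetic groups II, in \emph{Manifolds and Lie Groups}, Progr. Math. {\bf 14}, Birkh\"auser, 1981.

\bibitem[B-S73]{BS}
{\sc A. Borel, J.-P. Serre}, Corners and arithmetic groups, \emph{Comment. Math. Helv.}, {\bf 48}, 1973.

\bibitem[Car12]{Car}
{\sc A. Caraiani}, Local-global compatibility and the action of monodromy on nearby cycles, \emph{Duke Math. J.}, {\bf 161}, 2012.

\bibitem[DHL92]{DHL}
{\sc W. Duke, R. Howe, J.-S. Li}, Estimating Hecke eigenvalues of Siegel modular forms, \emph{Duke Math. J.}, {\bf 67}, 1992.

\bibitem[FMT89]{FMT}
{\sc J. Franke, Yu. Manin, Yu. Tschinkel}, Rational points of bounded height on Fano varieties, \emph{Invent. Math.}, {\bf 95}, 1989.

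\bibitem[G-V17]{GV}
{\sc R. Ganapathy, S. Varma}, On the local Langlands correspondence for split classical groups over local function fields, \emph{J. Inst. Math. Jussieu}, {\bf 16}, 2017.

\bibitem[GPR87]{GPR}
{\sc S. Gelbart, I. Piatetski-Shapiro, S. Rallis}, \emph{Explicit Constructions of Automorphic $L$-Functions}, Lecture Notes in Math. {\bf 1254}, Springer, 1987.

\bibitem[G-T10]{GT}
{\sc B. Green, T. Tao}, Linear equations in primes, \emph{Ann. of Math.}, {\bf 171}, 2010.

\bibitem[Gro96]{Gro}
{\sc B. Gross}, Groups over $\Z$, \emph{Invent. Math.}, {\bf 124}, 1996.

\bibitem[Hal26]{HD}
{\sc C. Halleck-Dub\'e}, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.

\bibitem[Ish24]{Ish}
{\sc H. Ishimoto}, The endoscopic classification of representations of non-quasi-split odd special orthogonal groups for generic parameters, \emph{Int. Math. Res. Not.}, 2024.

\bibitem[I-S00]{IS}
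{\sc H. Iwaniec, P. Sarnak}, The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros, \emph{Israel J. Math.}, {\bf 120}, 2000.

\bibitem[Kat82]{Kat}
{\sc S. Kato}, Irreducibility of principal series representations for Hecke algebras of affine type, \emph{J. Fac. Sci. Univ. Tokyo}, {\bf 28}, 1982.

\bibitem[K-S99]{KS}
{\sc N. Katz, P. Sarnak}, Zeroes of zeta functions and symmetry, \emph{Bull. Amer. Math. Soc.}, {\bf 36}, 1999.

\bibitem[K-M99]{KM}
{\sc E. Kowalski, P. Michel}, The analytic rank of $J_0(q)$ and zeros of automorphic $L$-functions, \emph{Duke Math. J.}, {\bf 100}, 1999.

\bibitem[Lan71]{Lan}
{\sc R. P. Langlands}, \emph{Euler Products}, Yale University Press, 1971.

\bibitem[L-V07]{LV}
{\sc E. Lindenstrauss, A. Venkatesh}, Existence and Weyl's law for spherical cusp forms, \emph{Geom. Funct. Anal.}, {\bf 17}, 2007.

\bibitem[L-S20]{LS}
{\sc J. Lust, S. Stevens}, On depth zero $L$-packets for classical groups, \emph{Proc. London Math. Soc.}, {\bf 121}, 2020.

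\bibitem[Lus84]{Lus}
{\sc G. Lusztig}, \emph{Characters of Reductive Groups over a Finite Field}, Ann. of Math. Studies {\bf 107}, 1984.

\bibitem[M-P96]{MP}
{\sc A. Moy, G. Prasad}, Jacquet functors and unrefined minimal $K$-types, \emph{Comment. Math. Helv.}, {\bf 71}, 1996.

\bibitem[N-V21]{NV}
{\sc P. Nelson, A. Venkatesh}, The orbit method and analysis of automorphic forms, \emph{Acta Math.}, {\bf 226}, 2021.

\bibitem[Oi18]{Oi}
{\sc M. Oi}, Depth preserving property of the local Langlands correspondence for quasi-split classical groups in a large residual characteristic, arXiv:1804.10901.

\bibitem[Pan09]{Pan}
{\sc O. Paniagua-Taboada}, Some consequences of Arthur's conjectures for special orthogonal even groups, arXiv preprint, 2009.

\bibitem[Rod75]{Rod}
{\sc F. Rodier}, Mod\`ele de Whittaker et caract\`eres de repr\'esentations, in \emph{Non-Commutative Harmonic Analysis}, Lecture Notes in Math. {\bf 466}, Springer, 1975.

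\bibitem[Rog55]{Rog}
{\sc C. A. Rogers}, Mean values over the space of lattices, \emph{Acta Math.}, {\bf 94}, 1955.

\bibitem[S-X91]{SX}
{\sc P. Sarnak, X. Xue}, Bounds for multiplicities of automorphic representations, \emph{Duke Math. J.}, {\bf 64}, 1991.

\bibitem[Shi24]{Shi}
{\sc S. W. Shin}, Weak transfer from classical groups to general linear groups, \emph{Essent. Number Theory}, {\bf 3}, 2024.

\bibitem[S-T16]{ST}
{\sc S. W. Shin, N. Templier}, Sato--Tate theorem for families and low-lying zeros of automorphic $L$-functions, \emph{Invent. Math.}, {\bf 203}, 2016.

\bibitem[Ta\"{\i}19]{Tai}
{\sc O. Ta\"{\i}bi}, Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups, \emph{J. Eur. Math. Soc.}, {\bf 21}, 2019.

\bibitem[Tsu12]{Tsu}
{\sc M. Tsuzuki}, Spectral average of central values of automorphic $L$-functions for holomorphic cusp forms on $SO_0(m,2)$, I, \emph{J. Number Theory}, {\bf 132}, 2012.

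\bibitem[Van99]{Van}
{\sc J. VanderKam}, The rank of quotients of $J_0(N)$, \emph{Duke Math. J.}, {\bf 97}, 1999.

\bibitem[Wai19]{Wai}
{\sc F. Waibel}, Moments of spinor $L$-functions and symplectic Kloosterman sums, \emph{Q. J. Math.}, {\bf 70}, 2019.

\bibitem[Wal03]{Wald}
{\sc J.-L. Waldspurger}, La formule de Plancherel pour les groupes $p$-adiques, d'apr\`es Harish-Chandra, \emph{J. Inst. Math. Jussieu}, {\bf 2}, 2003.

\bibitem[Wal84]{Wal}
{\sc N. Wallach}, On the constant term of a square integrable automorphic form, in \emph{Operator Algebras and Group Representations II}, Pitman, 1984.

\bibitem[Xu17]{Xu}
{\sc B. Xu}, On the cuspidal support of discrete series for $p$-adic quasisplit $Sp(N)$ and $SO(N)$, \emph{Manuscripta Math.}, {\bf 154}, 2017.

\end{thebibliography}
\end{document}
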